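\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Band matrices in $1$-d: an exact solution]{The delocalized phase of random band matrices in $1$-d:\\ an exact solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

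\begin{abstract}
We compute the joint law of the eigenvalues of a one-dimensional random band matrix, for every size $N$ and every width $W$. For the unitary band matrix built from independent Haar blocks, the spectrum is a mixture of determinantal processes with kernels
$$\frac{\sin\frac12(\varphi(x)-\varphi(y))}{\sin\frac12(x-y)}\;,$$
where $\varphi$ is distributed as the scattering phase of the same system opened at its two ends. We deduce that, for $N\le W^2$, the spectrum in a window containing $K$ eigenvalues on average is at total variation distance at most $(4\pi KN/W^2)^{1/2}$ from that of a Haar unitary matrix, and that this distance is bounded below as soon as $K\ge CW^2/N$. Random matrix statistics thus hold in total variation under the sole condition $W^2/N\to\infty$, and they hold up to the Thouless energy and not beyond. We also obtain the joint eigenvalue density of the real and complex Gaussian band matrices: it is that of a log-gas in an explicit random potential.
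\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article starts from the description, due to Dumaz and Labb\'e~\cite{DL}, of the delocalized phase of the Anderson Hamiltonian $-\partial_t^2+dB$ on $(0,L)$. Near an energy $E\sim L/\tau$, the rescaled spectrum of this operator converges to the point process of Kritchevski, Valk\'o and Vir\'ag~\cite{KVV}
\begin{equation}\label{Eq:Sch}
\mathrm{Sch}_\tau=\{\lambda\in\R:\ \Theta_\lambda(1)\in\pi\Z\}\;,
\end{equation}
where $\lambda\mapsto\Theta_\lambda(1)$ is a random increasing phase. The spectrum is therefore a picket fence read through a random phase, and delocalization sets in when this phase becomes linear.

The picket fence is an artefact of having a single channel. In a wire with many channels, the delocalized phase should carry the statistics of random matrix theory. The basic model for such a wire is a random band matrix of size $N$ and width $W$. The role of $\tau$ is then played by $N/W^2$, and a transition from Wigner--Dyson to Poisson statistics at $N\asymp W^2$ was predicted in~\cite{CMI,FM}. Moreover, according to Altshuler and Shklovskii~\cite{AS}, random matrix theory should describe the spectrum precisely in the windows that are smaller than the \emph{Thouless energy}, that is, in those containing much fewer than $W^2/N$ eigenvalues.

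Much is now known for Hermitian models. Yau and Yin~\cite{YY} and Erd\H{o}s and Riabov~\cite{ER} proved bulk universality for $W\ge N^{1/2+\eps}$, and M.~and T.~Shcherbina~\cite{SS} had obtained the two-point function up to a logarithmic factor from the threshold. On the other side, and up to logarithms, Drogin~\cite{Drogin} proved localization and Fan and Zou~\cite{FZ} proved Poisson statistics. For a Gaussian block model, Ghosal and Remy~\cite{GR} established quantum unique ergodicity whenever $N/W^2\to0$, constructed the limit at $N/W^2\to\tau$, and showed that it tends to the sine process as $\tau\downarrow0$. Variances of linear statistics far above the Thouless energy were computed by Erd\H{o}s and Knowles~\cite{EK}. These works leave two questions open.
\begin{enumerate}
\item What is the joint law of the eigenvalues of a band matrix? Is it, as in \eqref{Eq:Sch}, a universal process read through a random phase?
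\item In how large a window is the spectrum indistinguishable, by any test, from that of a full random matrix?
\end{enumerate}
We answer both for the unitary band matrix with Haar blocks, and we also compute the joint law for the Gaussian band matrices.

\subsection*{A duality between closed and open wires}

Let $W\ge1$, $n\ge2$ and $N=nW$, and split $\C^N$ into $n$ blocks of size $W$. Let $g_1,\dots,g_{n-1}$ be independent Haar distributed elements of $U(2W)$. We let $g_j$ act on the blocks $j$ and $j+1$, and as the identity on the others. We set
$$U:=(g_1g_3\cdots)(g_2g_4\cdots)\;.$$
This is a unitary matrix with $U_{xy}=0$ for $|x-y|\ge3W$. It is a block CMV matrix, or scattering zipper~\cite{MSB}, and describes a $W$-channel Dirac particle moving between $n-1$ equally spaced scatterers, with reflecting boundary conditions.

Let $A$ be the matrix obtained from $U$ by deleting its first $W$ and last $W$ rows and columns. It describes the wire \emph{opened} at both ends, and its eigenvalues, the resonances, lie a.s.~in the open unit disc. We complete them with $2W$ zeros into a list $a_1,\dots,a_N$. The scattering phase $\varphi:\R\to\R$ is the continuous increasing function defined, up to a multiple of $2\pi$, by
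\begin{equation}\label{Eq:Phase}
e^{i\varphi(x)}=\prod_{j=1}^N\frac{e^{ix}-a_j}{1-\bar a_je^{ix}}\;,\qquad\text{and we set}\quad K_\varphi(x,y):=\frac{\sin\frac12(\varphi(x)-\varphi(y))}{\sin\frac12(x-y)}\;.
\end{equation}
We identify the unit circle $\T$ with $[0,2\pi)$ and endow it with the measure $dx/2\pi$.

\begin{theorem}[Duality]\label{Th:Duality}
For all $W\ge1$ and $n\ge2$, the eigenvalues of $U$, listed in uniform random order, have the following density on $\T^N$:
\begin{equation}\label{Eq:Density}
\frac1{N!}\prod_{k<l}|z_k-z_l|^2\ \E\bigg[\frac{\prod_{i,j}(1-a_i\bar a_j)}{\prod_{k=1}^N|\det(z_k-A)|^2}\bigg]\;.
\end{equation}
Equivalently, the spectrum of $U$ has the law of the point process obtained by first sampling $\varphi$, and then the determinantal process with kernel $K_\varphi$. In particular, its correlation functions are
$$\rho_k(x_1,\dots,x_k)=\E\Big[\det\big(K_\varphi(x_i,x_j)\big)_{1\le i,j\le k}\Big]\;.$$
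\end{theorem}

When $\varphi(x)=Nx$, the kernel $K_\varphi$ is that of the circular unitary ensemble (CUE), the spectrum of a Haar element of $U(N)$. Theorem \ref{Th:Duality} is thus the many-channel counterpart of \eqref{Eq:Sch}, with the sine kernel in place of the picket fence. No limit is involved: the same formula covers the localized, critical and delocalized regimes. For $k=2$ it gives
\begin{equation}\label{Eq:Rho2}
\rho_2(x,y)=\E[\varphi'(x)\varphi'(y)]-\frac{1-\E\cos(\varphi(x)-\varphi(y))}{2\sin^2\frac12(x-y)}\;,
\end{equation}
an exact form of the splitting into a smooth and an oscillating part that Andreev and Altshuler~\cite{AA} obtained by a saddle point approximation.

\begin{remark}
The theorem is an identity in law: we do not claim that it describes the spectrum of $U$ given its own submatrix $A$. For $W=1$ and $n=3$, it predicts that $\E|\Tr U^k|^2$ equals $5/4$, $19/9$ and $45/16$ for $k=1,2,3$, which can be confirmed by hand.
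\end{remark}

\subsection*{Universality up to the Thouless energy}

For an arc $\cI\subset\T$ of length $|\cI|$, let $d(\cI)$ be the total variation distance between the laws of the restrictions to $\cI$ of the spectrum of $U$ and of the CUE of size $N$. The Thouless energy of our model is $n^{-2}$.

\begin{theorem}[Below the Thouless energy]\label{Th:Upper}
Assume that $2\le n\le W$. For every arc $\cI$,
$$d(\cI)\le n\sqrt{2|\cI|}\;.$$
Furthermore, for all $x\ne y$,
$$\bigg|\frac{\rho_2(x,y)}{N^2}-1+\frac{\sin^2\frac N2(x-y)}{N^2\sin^2\frac12(x-y)}\bigg|\le4\Big(\frac N{W^2}\Big)^2\;.$$
\end{theorem}

\begin{theorem}[Above the Thouless energy]\label{Th:Lower}
There exist universal constants $c_0,C_0>0$ such that $d(\cI)\ge c_0$ whenever $2\le n\le W$ and $n^2|\cI|\ge C_0$.
\end{theorem}

If $\cI$ contains $K$ eigenvalues on average, then $n^2|\cI|=2\pi KN/W^2$. Hence any event that depends on a window of $o(W^2/N)$ mean spacings has asymptotically the same probability for $U$ as for the CUE, and this fails for $CW^2/N$ mean spacings. This answers the second question. Taking $K$ fixed, we find that as $N\to\infty$ with $N\le W^2$, the distance $d(\cI)$ vanishes on all microscopic windows \emph{if and only if} $N/W^2\to0$; in that case the local limit is the sine process. The error in the two-point function has the order predicted by Kravtsov and Mirlin~\cite{KM}.

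\subsection*{Gaussian band matrices}

Let $\F=\R$ if $\beta=1$ and $\F=\C$ if $\beta=2$, and let $1\le W<N$ be arbitrary integers. Let $H$ have density proportional to $\exp(-\frac\beta4\Tr H^2)$ on the space of self-adjoint $N\times N$ matrices over $\F$ such that $H_{xy}=0$ for $|x-y|>W$. In other words, $H$ is a GOE or GUE matrix whose entries outside the band have been erased. Let $\cP$ be the vector space of $W\times W$ matrices $P$ with entries in $\F[x]$ such that
$$\deg P_{bs}\le\frac{N-b-s}{W}\;,\qquad1\le b,s\le W\;,$$
the entry being $0$ when this bound is negative. Let $dP$ be the Lebesgue measure on $\cP$.

\begin{theorem}\label{Th:Gauss}
The joint density of the eigenvalues of $H$ is proportional to
$$\prod_{k<l}|\lambda_k-\lambda_l|^\beta\ e^{-\frac\beta4\sum_k\lambda_k^2}\int_{\cP}\ \prod_{k=1}^N\det\big(I+P(\lambda_k)P(\lambda_k)^*\big)^{-\beta/2}\,dP\;.$$
\end{theorem}

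The spectrum of $H$ is therefore a log-gas in the random potential $x^2/2+\ln\det(I+P(x)P(x)^*)$, where the density of $P$ is proportional to the partition function of this gas. It is a mixture of determinantal processes for $\beta=2$, and of Pfaffian processes for $\beta=1$. In this setting we have not identified $P$ with an open wire with independent scatterers, and we do not prove the analogues of Theorems \ref{Th:Upper} and \ref{Th:Lower} for $H$.

\subsection*{Relation to earlier exact formulas}

The tridiagonal and CMV models of~\cite{DE,KN} are solvable because the law of their entries varies along the diagonal in a specific way. The closest work to ours is that of Rider and Valk\'o~\cite{RiV}. They bias the block tridiagonal form~\cite{BV} of the GOE or GUE by a positive power of a square block Vandermonde determinant, and compute the eigenvalue density for a few exponents. Their matrices are again inhomogeneous. For $W=1$ and identically distributed entries, eigenvalue densities can be written with the scattering coordinates of the Toda lattice, see~\cite{Spohn}. We know of no earlier formula for homogeneous band matrices of general width.

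Our first step uses the same biasing principle as~\cite{RiV}. The observation is that the homogeneous model is reached with the \emph{negative} power $-W$ of the Gram determinant of a \emph{rectangular} block Vandermonde matrix. This weight is a Gaussian integral over a matrix polynomial $P$, after which the eigenvectors can be integrated out. The second step is an exact cancellation: the Jacobian of the map that sends a wire to one block of its transfer matrix matches the partition function of the log-gas, so that $P$ is this block for another wire with the same law. Theorem \ref{Th:Upper} is then reduced to a second moment estimate for the time delay $\varphi'$. We control it with a matrix version of the exponential functional that represents $\partial_\lambda\Theta_\lambda$ in~\cite{DL}. For continuous wires, this matrix functional and its first moments were studied by Grabsch and Texier~\cite{GT}, see also~\cite{GBL}.

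\medskip

Section \ref{Sec:Schur} collects the deterministic facts on the wire. Theorem \ref{Th:Duality} is proved in Section \ref{Sec:Duality}, Theorem \ref{Th:Upper} in Section \ref{Sec:Upper}, Theorem \ref{Th:Lower} in Section \ref{Sec:Lower} and Theorem \ref{Th:Gauss} in Section \ref{Sec:Gauss}. Throughout, $\|\cdot\|$ is the operator norm, $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm, and $\propto$ denotes equality up to a positive and finite factor that depends only on the dimensions (and on $\beta$).

\section{The Schur recursion}\label{Sec:Schur}

The material of this section is a version of the matrix Schur algorithm, see e.g.~\cite{DPS}. We write
$$g_j=\begin{pmatrix}\alpha_j&s_j\\t_j&\gamma_j\end{pmatrix}$$
with $W\times W$ blocks. We will use the following classical fact~\cite{Forrester}.
\begin{itemize}
\item[(H)] For $M\ge2W$, a $W\times W$ corner $\alpha$ of a Haar element of $U(M)$ has density proportional to $\det(I-\alpha^*\alpha)^{M-2W}$ on the ball $\{\|\alpha\|<1\}$.
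\end{itemize}
In particular $\alpha_j$ and $\gamma_j$ are uniform on the ball, and $s_j,t_j$ are a.s.~invertible.

Let $X,Y$ be $W\times W$ contractions. Let $g_0$ act as $X$ on the first block, let $g_n$ act as $Y$ on the last block, and set
$$D_{X,Y}(z):=\det(I-zg_0g_1\cdots g_n)\;.$$
This determinant does not depend on the order of the factors. Indeed, it is invariant under cyclic rotations of the product. As $g_0$ commutes with all the factors except $g_1$, it can be brought just before $g_1$. Then $g_0g_1$ can be brought just before $g_2$, and so on. Hence
$$\det(I-zU)=D_{I,I}(z)\;,\qquad\det(I-zA)=D_{0,0}(z)\;.$$
Since only spectra matter, \emph{from now on we take $U=g_1g_2\cdots g_{n-1}$}. This matrix is block upper Hessenberg, with subdiagonal blocks $t_1,\dots,t_{n-1}$. Its law is invariant under complex conjugation. It is also invariant under multiplication by $e^{i\theta}$, because a phase on the block $j+1$ can be absorbed in $g_j$, and a phase on the first block in $g_1$. Both invariances pass to $A$.

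For $|z|\le1$, set $X_0:=X$ and recursively
\begin{equation}\label{Eq:Rec}
B_j:=zX_{j-1}\;,\qquad M_j:=(I-\alpha_jB_j)^{-1}s_j\;,\qquad X_j:=\gamma_j+t_jB_jM_j\;.
\end{equation}
These are functions of $z$, and $B_j$ depends only on $g_1,\dots,g_{j-1}$.

\begin{lemma}\label{Lemma:Schur}
Almost surely the recursion is well defined, the $X_j(z)$ are contractions, and for $|z|,|w|\le1$,
\begin{gather}
I-X_j(w)^*X_j(z)=M_j(w)^*\big(I-B_j(w)^*B_j(z)\big)M_j(z)\;,\label{Eq:Flux}\\
D_{X,Y}(z)=\det(I-B_nY)\prod_{j=1}^{n-1}\det(I-\alpha_jB_j)\;.\label{Eq:Product}
\end{gather}
In particular $D_{X,0}$ does not vanish on the closed unit disc.
\end{lemma}

\begin{proof}
If $X_{j-1}$ is a contraction then $\|\alpha_jB_j\|<1$, and \eqref{Eq:Rec} says that $g_j\binom{B_jM_j}{I}=\binom{M_j}{X_j}$. The unitarity of $g_j$ gives \eqref{Eq:Flux}, and thus $X_j$ is a contraction. Let $U'$ be the restriction of $g_2\cdots g_n$ to the blocks $2,\dots,n$. Taking the Schur complement of the first block yields
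$$D_{X,Y}(z)=\det(I-B_1\alpha_1)\,\det\big(I-z(X_1\oplus I)U'\big)\;,$$
and \eqref{Eq:Product} follows by iteration.
\end{proof}

Replacing $z$ by $e^{i\theta}z$ has the same effect on the $X_j$ as multiplying all the $\alpha_j$ and $t_j$ by $e^{i\theta}$. Consequently
\begin{equation}\label{Eq:Rot}
X_j(e^{i\theta}\,\cdot)\overset{(d)}{=}X_j(\cdot)\;.
\end{equation}

\section{Proof of the duality}\label{Sec:Duality}

Let $\cM_p$ be the space of complex $W\times W$ matrix polynomials of degree at most $p$, endowed with the Lebesgue measure. In Subsection \ref{Subsec:Closed} we write the eigenvalue density of $U$ as an integral over $\cM_{n-2}$. In Subsection \ref{Subsec:Open} we compute the law of a random element of $\cM_{n-2}$ attached to the open wire. The theorem follows by comparing the two.

\subsection{The closed wire}\label{Subsec:Closed}

Let $\iota$ be the $N\times W$ matrix of the inclusion of the first block. For an $N\times N$ matrix $V$ and an $N\times W$ matrix $u$, let $\Gamma(V,u)$ be the Gram determinant of the $N-W$ columns of $(u,Vu,\dots,V^{n-2}u)$.

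\begin{lemma}\label{Lemma:Bias}
Let $V$ be Haar distributed in $U(N)$. For any measurable $F\ge0$ on $U(N)$ which is invariant under conjugation by $I\oplus U(N-W)$,
$$\E[F(V)]\propto\E\big[F(U)\,\Gamma(U,\iota)^W\big]\;.$$
\end{lemma}

\begin{proof}
The matrix $(\iota,U\iota,\dots,U^{n-2}\iota)$ is block upper triangular, with diagonal blocks $I,t_1,t_2t_1,\dots$ and a vanishing last block row. Therefore
\begin{equation}\label{Eq:Gamma}
\Gamma(U,\iota)^W=\prod_{j=1}^{n-1}|\det t_j|^{2W(n-1-j)}\;.
\end{equation}
We argue by induction on $n$, the case $n=2$ being trivial. Let $\tilde g_1$ have the law of $g_1$ biased by $|\det t_1|^{2W(n-2)}=\det(I-\alpha_1^*\alpha_1)^{N-2W}$. By (H), the top left corners of $\tilde g_1$ and $V$ have the same law. Two unitary matrices with the same top left corner lie in the same double coset of $I\oplus U(N-W)$. Hence $V$ has the law of $(I\oplus V_1)\tilde g_1(I\oplus V_2)$, where $V_1,V_2$ are independent Haar elements of $U(N-W)$, and so $\E[F(V)]=\E[F(\tilde g_1(I\oplus V_2))]$. The function $V_2\mapsto F(\tilde g_1(I\oplus V_2))$ is invariant under conjugation by $I\oplus U(N-2W)$, since this group commutes with $\tilde g_1$. The induction hypothesis produces the remaining factors of \eqref{Eq:Gamma}.
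\end{proof}

\begin{proposition}\label{Prop:Closed}
The eigenvalue density of $U$ is proportional to
$$\prod_{k<l}|z_k-z_l|^2\int_{\cM_{n-2}}\ \prod_{k=1}^N\det\big(I+P(z_k)^*P(z_k)\big)^{-1}dP\;.$$
\end{proposition}

\begin{proof}
Since $\Gamma(U,\iota)>0$ a.s., Lemma \ref{Lemma:Bias} shows that the spectrum of $U$ has the law of that of $V$ biased by $\Gamma(V,\iota)^{-W}$. Write $V=O^*ZO$, with $Z=\mathrm{diag}(z_1,\dots,z_N)$ and $O$ Haar distributed and independent of $Z$. The density we are looking for is then proportional to $\prod_{k<l}|z_k-z_l|^2\,\E[\Gamma(Z,u)^{-W}]$, where the expectation is over the uniform isometry $u=O\iota$.

Let $G$ be an $N\times W$ matrix of independent standard complex Gaussians. Then $G=uS^{1/2}$ in law, where $S$ is independent of $u$ and has density proportional to $(\det S)^{N-W}e^{-\Tr S}$ on positive matrices. We have
$$\Gamma(Z,G)^{-W}=\Gamma(Z,u)^{-W}(\det S)^{-(N-W)}\;,$$
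and the last factor has a finite expectation. We may therefore replace $u$ by $G$. Now the inverse of a Gram determinant is a Gaussian integral. Taking $W$ copies of it, and denoting by $G_k$ the $k$-th row of $G$, we get
\begin{align*}
\Gamma(Z,G)^{-W}&\propto\int\exp\Big(-\Big\|\sum_{j=0}^{n-2}Z^jGP_j\Big\|_{HS}^2\Big)dP_0\cdots dP_{n-2}\\
&=\int_{\cM_{n-2}}\prod_{k=1}^Ne^{-|G_kP(z_k)|^2}\,dP\;.
\end{align*}
The rows $G_k$ are independent and $\E[e^{-|G_kP(z_k)|^2}]=\det(I+P(z_k)^*P(z_k))^{-1}$. We conclude with Tonelli's theorem.
\end{proof}

\subsection{The open wire}\label{Subsec:Open}

We call $d\in\cM_p$ \emph{stable} if $\det d$ has no zero in the closed unit disc. The matrix Fej\'er--Riesz theorem~\cite{DR} states that a matrix trigonometric polynomial $w$ of degree at most $p$ which is positive definite on $\T$ can be written in a unique way as
\begin{equation}\label{Eq:FR}
w=q^*\Sigma q\ \text{ on }\T\;,\qquad\Sigma>0\ \text{constant},\quad q\in\cM_p\text{ stable},\quad q(0)=I\;.
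\end{equation}
If $\det q(z)=\prod_{i=1}^{pW}(1-c_iz)$, we set $R(q):=\prod_{i,j}(1-c_i\bar c_j)>0$.

\begin{lemma}\label{Lemma:Jac}
The Jacobian of the map $(\Sigma,q)\mapsto w$ is $(\det\Sigma)^{2Wp}R(q)$.
\end{lemma}

\begin{proof}
Both sides are parametrized by one Hermitian and $p$ complex matrices. The Jacobian is the determinant of the complexified differential, in which $\Sigma$ is a general matrix and $\tilde q(z)=\sum_kq_k^*z^{-k}$ varies independently of $q(z)=\sum_kq_kz^k$. Let $m(z):=z^p\tilde q(z)$. This polynomial is monic of degree $p$, and $\det m(z)=\prod_j(z-\bar c_j)$. Denoting variations by a dot,
$$z^p\dot w=m\,\xi+\eta\,q\;,\qquad\xi:=\dot\Sigma q+\Sigma\dot q\in\cM_p\;,\quad\eta:=z^p\dot{\tilde q}\,\Sigma\in\cM_{p-1}\;.$$
The map $(\dot\Sigma,\dot q,\dot{\tilde q})\mapsto(\xi,\eta)$ is triangular, with determinant $(\det\Sigma)^{2Wp}$.

By Euclidean division, any $h\in\cM_{2p}$ is uniquely of the form $m\,\mathrm{quo}(h)+\mathrm{rem}(h)$ with $\mathrm{quo}(h)\in\cM_p$ and $\mathrm{rem}(h)\in\cM_{p-1}$, and this change of coordinates has determinant $1$. In these coordinates $z^p\dot w$ becomes $(\xi+\mathrm{quo}(\eta q),\mathrm{rem}(\eta q))$. It remains to compute the determinant of
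$$\eta\mapsto\mathrm{rem}(\eta q)=\sum_kC^k\eta\,q_k\;,$$
where $C$ acts on each column of $\eta$ by $v\mapsto\mathrm{rem}(zv)$. The operator $C$ is the companion matrix of $m$, so its eigenvalues are the $\bar c_j$. Putting it in triangular form, we find $\prod_j\det q(\bar c_j)=R(q)$.
\end{proof}

For $(b,d)\in\cM_p^2$, let $\Phi(b,d)$ be the trigonometric polynomial equal to $d^*d-b^*b$ on $\T$. We set
$$\cV_p:=\{(b,d)\in\cM_p^2:\ d\text{ stable},\ \Phi(b,d)=I\}\;,$$
$$\nu_p:=|\det d(0)|^{-4W}\,\delta(\Phi-I)\,db\,dd\;.$$
By Lemma \ref{Lemma:Jac}, $\Phi$ is a submersion on the open set where $d$ is stable. The notation $\delta(\Phi-I)\,db\,dd$ stands for the measure on the fibre $\cV_p$ given by the coarea formula. It transforms like the Lebesgue measure under changes of variables, and can be computed by solving the constraints one group at a time.

The wire provides random elements of these manifolds. Set $(b_0,d_0):=(0,I)$ and
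$$d_j:=s_j^{-1}(d_{j-1}-z\alpha_jb_{j-1})\;,\qquad b_j:=zt_jb_{j-1}+\gamma_jd_j\;.$$
By induction, $b_jd_j^{-1}$ is the solution $X_j$ of \eqref{Eq:Rec} started from $X=0$, and $d_j=s_j^{-1}(I-\alpha_jB_j)d_{j-1}$. Thus \eqref{Eq:Product} gives
\begin{equation}\label{Eq:detd}
\det d_{n-1}(z)=\det d_{n-1}(0)\,\det(I-zA)\;.
\end{equation}

\begin{lemma}\label{Lemma:Strip}
For $0\le p\le n-2$, the law of $(b_{p+1},d_{p+1})$ is proportional to $\nu_p$.
\end{lemma}

\begin{proof}
For $\|\gamma\|<1$, let $\varrho:=(I-\gamma^*\gamma)^{1/2}$, $\varrho_*:=(I-\gamma\gamma^*)^{1/2}$ and
$$T_\gamma(b,d):=\big(\varrho_*^{-1}(b+\gamma d),\ \varrho^{-1}(d+\gamma^*b)\big)\;.$$
This linear map has inverse $T_{-\gamma}$. It preserves $d^*d-b^*b$, and therefore the Lebesgue measure. By (H) and the double coset argument of Lemma \ref{Lemma:Bias}, we can write
$$g_j=\begin{pmatrix}v&0\\0&I\end{pmatrix}\begin{pmatrix}-\gamma^*&\varrho\\\varrho_*&\gamma\end{pmatrix}\begin{pmatrix}v'&0\\0&I\end{pmatrix},$$
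where $\gamma,v,v'$ are independent, $\gamma$ is uniform on the ball and $v,v'$ are Haar in $U(W)$. The recursion then reads $(b_j,d_j)=T_\gamma(zv'b_{j-1},v^{-1}d_{j-1})$. The measures $\nu_p$ are invariant under $(b,d)\mapsto(v'b,v^{-1}d)$. It thus suffices to prove that, in the coordinates
\begin{equation}\label{Eq:Coord}
(b,d)=T_\gamma(z\hat b,\hat d)\;,
\end{equation}
we have $\nu_p\propto d\gamma\otimes\nu_{p-1}$, where $\nu_{-1}$ is the law of $(0,v)$.

If $(b,d)\in\cV_p$ then $\|bd^{-1}\|<1$ on $\T$, hence on the closed disc by the maximum principle. So $\cV_p$ is contained in the open set where $d(0)$ is invertible and $\gamma:=b(0)d(0)^{-1}$ has norm less than $1$. On this set, \eqref{Eq:Coord} defines smooth coordinates $(\gamma,\hat b,\hat d)$ with $\hat b\in\cM_{p-1}$ and $\hat d\in\cM_p$. The coefficients of positive degree are transformed by $T_\gamma$, while $d(0)=\varrho^{-1}\hat d(0)$ and $b(0)=\gamma d(0)$. Therefore $db\,dd=|\det d(0)|^{2W}(\det\varrho)^{-2W}d\gamma\,d\hat b\,d\hat d$, that is,
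\begin{equation}\label{Eq:Change}
|\det d(0)|^{-4W}db\,dd=|\det\hat d(0)|^{-2W}d\gamma\,d\hat b\,d\hat d\;.
\end{equation}
Moreover $\Phi(b,d)=\Phi(\hat b,\hat d)$. On the set $\{\Phi=I\}$, the polynomial $d$ is stable if and only if $\hat d$ is, because
$$\hat d=\varrho^{-1}(I-\gamma^*bd^{-1})d\;,\qquad d=\varrho^{-1}(I+z\gamma^*\hat b\hat d^{-1})\hat d\;.$$

If $p=0$, the constraint says that $\hat d$ is unitary, and \eqref{Eq:Change} induces $d\gamma$ times the Haar measure. If $p\ge1$, the coefficient of $z^p$ in $\Phi(\hat b,\hat d)$ is $\hat d(0)^*$ times the coefficient of $z^p$ in $\hat d$. Integrating out the latter sets it to $0$ and produces a factor $|\det\hat d(0)|^{-2W}$. Together with \eqref{Eq:Change}, this gives $\nu_p\propto d\gamma\otimes\nu_{p-1}$.
\end{proof}

\begin{proposition}\label{Prop:Open}
For $b\in\cM_{n-2}$, let $(\Sigma_b,q_b)$ be the factorization \eqref{Eq:FR} of $I+b^*b$. The polynomial $b_{n-1}$ has a density on $\cM_{n-2}$ proportional to
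$$(\det\Sigma_b)^{-N}\,R(q_b)^{-1}\;.$$
\end{proposition}

\begin{proof}
Let $p=n-2$. We write $d=d(0)q$ and $\Sigma=d(0)^*d(0)$, so that $w=d^*d$ is given by \eqref{Eq:FR}. The image of the Lebesgue measure on square complex matrices under $d(0)\mapsto\Sigma$ is proportional to $d\Sigma$. Hence the image of $dd$ is proportional to $(\det\Sigma)^{Wp}d\Sigma\,dq$, which equals $(\det\Sigma)^{-Wp}R(q)^{-1}dw$ by Lemma \ref{Lemma:Jac}. The constraint sets $w=I+b^*b$. So the marginal of $\nu_p$ in $b$ has density proportional to $(\det\Sigma_b)^{-W(p+2)}R(q_b)^{-1}$, and $W(p+2)=N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Duality}]
On $\T$ we have $\det(I+b^*b)=\det\Sigma_b\,|\det q_b|^2$. The integral in Proposition \ref{Prop:Closed} therefore equals
$$\int_{\cM_{n-2}}\frac{(\det\Sigma_b)^{-N}}{\prod_k|\det q_b(z_k)|^2}\,db\ \propto\ \E\bigg[\frac{\prod_{i,j}(1-a_i\bar a_j)}{\prod_k|\det(I-z_kA)|^2}\bigg]\;,$$
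by Proposition \ref{Prop:Open} and \eqref{Eq:detd}. As $|\det(I-z_kA)|=|\det(z_k-\bar A)|$ and $\bar A$ has the law of $A$, we obtain \eqref{Eq:Density} up to a constant factor.

Now fix $a_1,\dots,a_N$. The functions $z^k/\prod_j(1-\bar a_jz)$, $0\le k<N$, span the orthogonal complement of $e^{i\varphi}H^2$ in the Hardy space $H^2$. The projection $\Pi_\varphi$ onto this space has kernel
\begin{equation}\label{Eq:Pi}
\Pi_\varphi(x,y)=\frac{1-e^{i(\varphi(x)-\varphi(y))}}{1-e^{i(x-y)}}\;,
\end{equation}
which defines the same determinantal process as $K_\varphi$. If the $a_j$ are distinct, another basis is given by the functions $(1-\bar a_jz)^{-1}$, and the density of this process is
$$\frac1{N!}\,\frac{|\det((1-\bar a_jz_k)^{-1})|^2}{\det((1-a_i\bar a_j)^{-1})}=\frac1{N!}\prod_{k<l}|z_k-z_l|^2\,\frac{\prod_{i,j}(1-a_i\bar a_j)}{\prod_{j,k}|z_k-a_j|^2}$$
by Cauchy's determinant formula. By continuity the last expression is valid for all $a_j$. So \eqref{Eq:Density} is the average of these probability densities, and the constant factor is $1$.
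\end{proof}

\section{Below the Thouless energy}\label{Sec:Upper}

In this section and the next one we assume that $2\le n\le W$. We first show that $\varphi'$ is close to $N$, and then convert this information into a bound in total variation.

\subsection{The time delay}

We run the recursion \eqref{Eq:Rec} from $X=I$. By \eqref{Eq:Flux}, $B_j(z)$ is unitary for $z\in\T$. Fix such a $z$ and introduce the Wigner--Smith matrices $Q_j:=zB_j(z)^*B_j'(z)$. Differentiating \eqref{Eq:Flux} with respect to $z$ at $w=z$, we find
\begin{equation}\label{Eq:Kesten}
Q_1=I\;,\qquad Q_{j+1}=I+M_j^*Q_jM_j\;.
\end{equation}
We will also need the following identity, valid for $|z|\le1$. It follows from $s_js_j^*=I-\alpha_j\alpha_j^*$. With $F_j:=(I-\alpha_jB_j)^{-1}\alpha_j$,
\begin{equation}\label{Eq:MM}
M_jM_j^*=I+F_jB_j+B_j^*F_j^*-F_j(I-B_jB_j^*)F_j^*\;.
\end{equation}

\begin{lemma}\label{Lemma:Moments}
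For $1\le j\le n$ we have
$$\E[\Tr Q_j]=jW\;,\qquad\mathrm{Var}(\Tr Q_j)\le j^4\;,\qquad\E[\Tr Q_j^2]\le5Wj^3\;.$$
\end{lemma}

\begin{proof}
Given $g_1,\dots,g_{j-1}$, the matrix $g_j(B_j\oplus I)$ is Haar distributed. So $S:=M_jM_j^*$ is independent of $Q_j$, and by \eqref{Eq:MM} it has the law of the Hermitian part of $C=2(I-\alpha)^{-1}-I$, with $\alpha$ uniform on the ball. The matrix $C=S+iS'$ has density proportional to $|\det(I+C)|^{-4W}$ on $\{S>0\}$. Substituting $S'=(I+S)^{1/2}S''(I+S)^{1/2}$ and integrating over $S''$, we see that $S$ has density proportional to $\det(I+S)^{-3W}$. This is the law of $\Xi^{-1/2}\Xi'\,\Xi^{-1/2}$, where $\Xi$ and $\Xi'$ are independent $W\times W$ complex Wishart matrices with $2W$ and $W$ degrees of freedom.

Let $\mathsf F$ be the flip on $\C^W\otimes\C^W$. The first moments of complex Wishart matrices and of their inverses are known~\cite{GLM}: $\E[\Xi']=WI$, $\E[\Xi^{-1}]=I/W$, and
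$$\E[\Xi'\otimes\Xi']=W(W+\mathsf F)\;,\qquad\E[\Xi^{-1}\otimes\Xi^{-1}]=\big(W(W-\mathsf F)\big)^{-1}\;.$$
Hence $\E[S]=I$, which gives $\E[\Tr Q_j]=jW$. Furthermore $\E[S\otimes S]$ equals $e^{\kappa}$ on symmetric tensors and $e^{-\kappa}$ on antisymmetric ones, where $\kappa:=\ln\frac{W+1}{W-1}$. Let
$$m_j^\pm:=\E\big[(\Tr Q_j)^2\pm\Tr Q_j^2\big]=\E\Tr\big[(1\pm\mathsf F)(Q_j\otimes Q_j)\big]\;.$$
From \eqref{Eq:Kesten} we get $m_{j+1}^\pm=e^{\pm\kappa}m_j^\pm+(2j+1)W(W\pm1)$, with $m_1^\pm=W(W\pm1)$. Solving this recursion, and writing $l=j-i$,
\begin{align*}
\mathrm{Var}(\Tr Q_j)&=\sum_{i=1}^j(2i-1)\big(W^2(\cosh\kappa l-1)+W\sinh\kappa l\big)\;,\\
\E[\Tr Q_j^2]&=\sum_{i=1}^j(2i-1)\big(W^2\sinh\kappa l+W\cosh\kappa l\big)\;.
\end{align*}
We have $W\kappa\le2\ln3<2.2$ and $\kappa l\le\kappa(W-1)\le2$. On $[0,2]$, $\cosh u-1\le0.7u^2$ and $\sinh u\le2u$. The two brackets are thus bounded by $5l(l+1)$ and $5Wj$ respectively. Since $\sum_i(2i-1)l(l+1)=j^2(j^2-1)/6$ and $\sum_i(2i-1)=j^2$, the lemma follows.
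\end{proof}

\begin{proposition}\label{Prop:Delay}
For every $x$, we have $\E[\varphi'(x)]=N$ and $\mathrm{Var}(\varphi'(x))\le n^4$.
\end{proposition}

\begin{proof}
Let $z=e^{-ix}$. For $|\zeta|\le1$ set $\sigma(\zeta):=N-2\Re\big(z\partial_z\ln D_{\zeta I,0}(z)\big)$. By Lemma \ref{Lemma:Schur}, $\sigma$ is harmonic in a neighbourhood of the closed disc, and \eqref{Eq:Phase} shows that $\sigma(0)=\varphi'(x)$. For $|\zeta|=1$, the phase $\zeta$ can be absorbed in $g_1$, so that $\sigma(\zeta)$ has the law of $\sigma(1)$. By the mean value property and Jensen's inequality, it suffices to check that $\sigma(1)=\Tr Q_n$. The last term of \eqref{Eq:MM} vanishes on $\T$, and $B_jQ_j=zB_j'$. Hence
$$\Tr Q_{j+1}-\Tr Q_j-W=2\Re\Tr(F_jB_jQ_j)=-2\Re\big(z\partial_z\ln\det(I-\alpha_jB_j)\big)\;.$$
We sum over $j$ and apply \eqref{Eq:Product}.
\end{proof}

\subsection{Comparison of determinantal processes}

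The next lemma combines the dilation of a determinantal process into a projection process~\cite{Lyons} with a bound on the overlap of two Slater determinants. Related estimates appear in~\cite{Baraud}.

\begin{lemma}\label{Lemma:TV}
Let $\Pi,\Pi'$ be orthogonal projections of finite rank on $L^2(\T)$. The total variation distance between the restrictions to $\cI$ of the associated determinantal processes is at most $2\|(\Pi-\Pi')\un_\cI\|_{HS}$.
\end{lemma}

\begin{proof}
Let $K=\un_\cI\Pi\un_\cI$ and $K'=\un_\cI\Pi'\un_\cI$. Let $\cE\subset L^2(\cI)$ be a subspace of finite dimension $r$ that contains both ranges. The map
$$J:\cE\to L^2(\cI)\oplus\cE\;,\qquad f\mapsto\big(K^{1/2}f,(1-K)^{1/2}f\big)$$
is an isometry. We identify the target with $L^2(\cI\sqcup\{1,\dots,r\})$. The determinantal process associated with the projection $JJ^*$ restricts on $\cI$ to the one with kernel $K$. Its density is $|\Psi|^2$, where $\Psi$ is the normalized Slater determinant of the image under $J$ of a fixed orthonormal basis of $\cE$. Define $J'$ and $\Psi'$ in the same way. By the Cauchy--Schwarz inequality, the square of the total variation distance between $|\Psi|^2$ and $|\Psi'|^2$ is at most
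\begin{align*}
1-|\langle\Psi,\Psi'\rangle|^2&=1-\det\big(I-J'^*(1-JJ^*)J'\big)\\
&\le\|(1-JJ^*)J'\|_{HS}^2\le\|J-J'\|_{HS}^2\;.
\end{align*}
The Araki--Yamagami inequality~\cite{AY} states that $\||T|-|T'|\|_{HS}^2\le2\|T-T'\|_{HS}^2$, where $|T|=(T^*T)^{1/2}$. We apply it to the restrictions to $\cE$ of $\Pi$ and $\Pi'$, and then of $1-\Pi$ and $1-\Pi'$. This yields $\|J-J'\|_{HS}^2\le4\|(\Pi-\Pi')\un_\cI\|_{HS}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Upper}]
For $|u|\le\pi$, set $\psi(x,u):=\varphi(x+u)-\varphi(x)-Nu$. By Proposition \ref{Prop:Delay}, this random variable is centered with variance at most $n^4u^2$. Let $\Pi'$ be the projection \eqref{Eq:Pi} associated with the phase $Nx$, which gives the CUE. As $|1-e^{iu}|\ge2|u|/\pi$,
\begin{align*}
\E\|(\Pi_\varphi-\Pi')\un_\cI\|_{HS}^2&=\int_\cI\int_{-\pi}^\pi\frac{\E|e^{i\psi(x,u)}-1|^2}{|1-e^{iu}|^2}\,\frac{du\,dx}{4\pi^2}\\
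&\le\frac{|\cI|}{16}\int_\R\min\Big(n^4,\frac4{u^2}\Big)du=\frac{n^2|\cI|}2\;.
\end{align*}
Theorem \ref{Th:Duality}, the convexity of the total variation distance and Lemma \ref{Lemma:TV} give $d(\cI)\le n\sqrt{2|\cI|}$.

We turn to \eqref{Eq:Rho2}. Its first term differs from $N^2$ by at most $n^4$. By Taylor's formula, $|\E\cos(Nu+\psi)-\cos Nu|\le n^4u^2/2$. So the second term differs from its CUE value by at most $n^4u^2/(4\sin^2\frac u2)\le\pi^2n^4/4$. Finally $1+\pi^2/4\le4$ and $n^4/N^2=(N/W^2)^2$.
\end{proof}

\section{Above the Thouless energy}\label{Sec:Lower}

We exhibit a linear statistic whose fluctuations are much larger for $U$ than for the CUE. Here $c,C>0$ are universal constants that may change from line to line. Fix an integer $3\le m\le n$, set $\omega:=n/m$ and
$$f(x):=(1-m^2|x|)_+^2\;,\qquad x\in[-\pi,\pi]\;.$$
Its Fourier coefficients are $\hat f(k)=m^{-2}h(k/m^2)$, where $h(\xi)=\frac2\pi(\xi-\sin\xi)/\xi^3$ is positive. In particular $\sum_k|k|\hat f(k)^2\le C$. For a configuration of angles $x_1,\dots,x_N$ we set
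$$\cL:=\sum_{k=1}^Nf(x_k)-N\hat f(0)\;.$$

\begin{proposition}\label{Prop:Fluct}
For the spectrum of $U$, we have $\|\cL\|_{L^{3/2}(\P)}\ge c\sqrt\omega$ and $\|\cL\|_{L^2(\P)}\le C\omega^2$.
\end{proposition}

We first explain how the theorem follows.

\begin{proof}[Proof of Theorem \ref{Th:Lower}]
Let $\lambda:=\frac c2\sqrt\omega$, with $c$ as in the proposition. By H\"older's inequality,
$$\E|\cL|^{3/2}\le\lambda^{3/2}+\|\cL\|_{L^2}^{3/2}\,\P(|\cL|>\lambda)^{1/4}\;,$$
so that $\P(|\cL|>\lambda)\ge c'\omega^{-9}$ for the spectrum of $U$, with $c'>0$ universal. For the CUE, $\E[e^{\pm\cL}]$ is a Toeplitz determinant which increases with $N$ to $\exp(\sum_{k\ge1}k\hat f(k)^2)$, by the strong Szeg\H{o} theorem~\cite[Chap.~6]{Simon}. The same event thus has probability at most $Ce^{-\lambda}$ for the CUE. Fix $\omega_0\ge1$ such that $Ce^{-\lambda}\le c'\omega^{-9}/2$ for all $\omega\ge\omega_0$.

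Assume that $n^2|\cI|\ge18\pi\omega_0^2$. Then $n\ge3\omega_0$, and $m:=\lfloor n/\omega_0\rfloor$ satisfies $m\ge3$ and $\omega_0\le\omega\le2\omega_0$. The support of $f$ has length $2/m^2\le8\omega_0^2/n^2\le|\cI|$. By rotation invariance we can assume that it is contained in $\cI$, and we obtain $d(\cI)\ge c'(2\omega_0)^{-9}/2$.
\end{proof}

\subsection{Return times}

We keep $X=I$ in \eqref{Eq:Rec} and expand $B_j(z)=\sum_kB_{j,k}z^k$. Since $B_j$ is unitary on $\T$,
$$p_j(k):=W^{-1}\,\E\|B_{j,k}\|_{HS}^2$$
is a probability distribution on the integers, the law of the time needed by a wave to come back out of the first $j$ blocks. By \eqref{Eq:Rot}, the $B_{j,k}$ are orthogonal in $L^2(\P)$ for distinct $k$. By Lemma \ref{Lemma:Moments}, $p_j$ has mean $j$ and second moment at most $5j^3$. For $\eps>0$ we set
$$u_j(\eps):=1-W^{-1}\|B_j(e^{-\eps/2})\|_{HS}^2\;,\qquad\text{so that}\quad\E[u_j(\eps)]=\sum_kp_j(k)(1-e^{-\eps k})\;.$$
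We write $\bar\E$ for the expectation combined with the uniform average over $j\in\{1,\dots,n-1\}$, and $\bar p$ for the corresponding average of the $p_j$.

\begin{lemma}\label{Lemma:Return}
We have $\bar\E[u_j(\eps)^2]\le4\eps$ for all $\eps>0$. Moreover there is a universal $\eta>0$ such that $\bar p([\eta m^2,m^2/\eta])\ge1/(48m)$.
\end{lemma}

\begin{proof}
Take $z=e^{-\eps/2}$ and condition on $g_1,\dots,g_{j-1}$. We average \eqref{Eq:MM} over a uniform phase multiplying $\alpha_j$. The second and third terms vanish. The expression $F_j(I-B_jB_j^*)F_j^*$ becomes a sum of non-negative matrices, the first of which is $\alpha_j(I-B_jB_j^*)\alpha_j^*$. The conditional expectation of the latter is $\frac12u_jI$. Hence that of $M_jM_j^*$ is at most $(1-\frac12u_j)I$. By \eqref{Eq:Flux}, $u_{j+1}\le\eps+W^{-1}\Tr[(I-B_j^*B_j)M_jM_j^*]$, and therefore
$$\E[u_{j+1}]\le\eps+\E[u_j]-\tfrac12\E[u_j^2]\;.$$
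Since $u_1\le\eps$ and $u_n\ge0$, summing over $j$ gives $\sum_{j<n}\E[u_j^2]\le2n\eps$. This proves the first claim.

Next we show that $\E[u_j]$ is non-decreasing in $j$. Let $\Psi(X)$ be the value of $\E\|B_j(z)\|_{HS}^2$ when the recursion starts from the contraction $X$. This function is continuous and plurisubharmonic on the closed ball. It equals $\Psi(I)$ on unitary matrices, as these can be absorbed in $g_1$. Applying the maximum principle to each singular value of $X$ in turn, we get $\Psi\le\Psi(I)$. Thus $\E\|B_{j+1}(z)\|_{HS}^2=\E[\Psi(X_1(z))]\le\E\|B_j(z)\|_{HS}^2$, as claimed.

Now take $\eps=m^{-2}$ and $i=\lfloor m/3\rfloor\ge m/6$. For $j\ge i$,
$$\E[u_j(\eps)]\ge\E[u_i(\eps)]\ge\eps i-\tfrac52\eps^2i^3\ge\frac{\eps i}2\ge\frac1{12m}\;.$$
At least half of the indices satisfy $j\ge i$, so that
\begin{equation}\label{Eq:Laplace}
\sum_k\bar p(k)(1-e^{-k/m^2})\ge\frac1{24m}\;.
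\end{equation}
On the other hand, the first claim with $\eps=1/y$ gives $\bar p([y,\infty))\le4/\sqrt y$ for all $y>0$. The terms $k>m^2/\eta$ thus contribute at most $4\sqrt\eta/m$ to \eqref{Eq:Laplace}, and the terms $k<\eta m^2$ at most $m^{-2}\int_0^{\eta m^2}4y^{-1/2}dy=8\sqrt\eta/m$. We choose $\eta$ such that $12\sqrt\eta=1/48$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Fluct}}

For the upper bound we use Theorem \ref{Th:Duality}. Given $\varphi$, the mean of $\cL$ is $\int f(\varphi'-N)\,dx/2\pi$, whose $L^2(\P)$-norm is at most $n^2/m^2$ by Proposition \ref{Prop:Delay}. Since $|\Pi_\varphi(x,y)|\le2/|e^{ix}-e^{iy}|$, its variance is
$$\frac12\iint(f(x)-f(y))^2\,|\Pi_\varphi(x,y)|^2\,\frac{dx\,dy}{4\pi^2}\le2\sum_k|k|\hat f(k)^2\le C\;.$$

We turn to the lower bound. For $G(z)=\sum_kG_kz^k$ analytic near the closed disc, set
$$\ell(G):=\sum_kk\hat f(k)G_k=i\int f'(x)G(e^{ix})\frac{dx}{2\pi}\;.$$
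We have $\cL=2\Re\sum_{k\ge1}\hat f(k)\Tr U^k$. Multiplying the last block column of $U$ by a phase $\zeta$ does not change its law, and averaging $\Tr U^k$ over $\zeta$ amounts to taking $\zeta=0$. By Jensen's inequality and \eqref{Eq:Product}, the $L^{3/2}$-norm of $\cL$ is thus at least that of
$$-2\Re\,\ell(\ln D_{I,0})=\sum_{j=1}^{n-1}\Delta_j\;,\qquad\Delta_j:=2\Re\sum_{q\ge1}\frac1q\,\ell\big(\Tr(\alpha_jB_j)^q\big)\;.$$
The $\Delta_j$ are bounded, because $\Im\ln\det(I-\alpha_jB_j)$ is. They are martingale increments, because the law of $\alpha_j$ is invariant under multiplication by a phase. By the Burkholder and Cauchy--Schwarz inequalities,
\begin{equation}\label{Eq:Burk}
\|\cL\|_{L^{3/2}}\ge c\,\E\Big[\Big(\sum_j\Delta_j^2\Big)^{1/2}\Big]\ge c\sqrt n\ \bar\E|\Delta_j|\;.
\end{equation}

The first Fourier coefficient of $\Delta_j$ with respect to the phase of $\alpha_j$ is $\Tr(\alpha_j\ell(B_j))$, so that $\E|\Delta_j|\ge\E|\Tr(\alpha_j\ell(B_j))|$. For a fixed matrix $T$, the first moments of the Haar measure give $\E|\Tr\alpha_jT|^2=\|T\|_{HS}^2/(2W)$ and $\E|\Tr\alpha_jT|^4\le\|T\|_{HS}^4/W^2$. By H\"older's inequality, $\E|\Tr\alpha_jT|\ge c\|T\|_{HS}/\sqrt W$. Hence
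$$\E|\Delta_j|\ge c\,\E\big[Y_j^{1/2}\big]\;,\qquad Y_j:=W^{-1}\|\ell(B_j)\|_{HS}^2\;.$$

By Lemma \ref{Lemma:Return} and the positivity of $h$,
$$\bar\E[Y_j]=\sum_kk^2\hat f(k)^2\,\bar p(k)\ge c/m\;.$$
Let $\mathsf P$ be the Poisson kernel at the point $r=\exp(-\frac1{2m^2})$. We have $|f'|\le C\mathsf P$ and $\ell(B_j)=\ell(B_j-B_j(r))$. Since $B_j$ is unitary on $\T$,
$$Y_j\le\frac CW\int\|B_j(e^{ix})-B_j(r)\|_{HS}^2\,\mathsf P(x)\frac{dx}{2\pi}=C\,u_j(m^{-2})\;.$$
Lemma \ref{Lemma:Return} then gives $\bar\E[Y_j^2]\le C/m^2$. By H\"older's inequality once more,
$$\bar\E\big[Y_j^{1/2}\big]\ge\bar\E[Y_j]^{3/2}\,\bar\E[Y_j^2]^{-1/2}\ge c/\sqrt m\;.$$
Inserting this bound into \eqref{Eq:Burk} completes the proof.\qed

\section{Gaussian band matrices}\label{Sec:Gauss}

We prove Theorem \ref{Th:Gauss} by adapting Subsection \ref{Subsec:Closed}. As the band has no block structure, the $W$-th power of one Gram determinant is replaced by a product of $W$ different ones. For an $N\times N$ matrix $V$ and an $N\times W$ matrix $u$ with columns $u_1,\dots,u_W$, set $k_{aW+b}:=V^au_b$ for $a\ge0$ and $1\le b\le W$. Let $\Gamma_m$ be the Gram determinant of $k_1,\dots,k_m$, and
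$$\tilde\Gamma(V,u):=\prod_{s=1}^W\Gamma_{N-s}\;.$$
We will use twice the identity
\begin{equation}\label{Eq:Hermite}
\sum_{s=1}^W\Big\lfloor\frac{M-s}W\Big\rfloor=M-W\;,\qquad M\in\Z\;.
\end{equation}

\emph{Step 1: Reduction to a full matrix.} Let $V$ have density proportional to $\exp(-\frac\beta4\Tr V^2)$ on all self-adjoint matrices. We recall its band form~\cite{BV}. Successively for $j=1,\dots,N-W$, conjugate by an orthogonal or unitary matrix acting on the coordinates $j+W,\dots,N$, which sends the corresponding part of the $j$-th column to a multiple of the $(j+W)$-th basis vector, with a uniform sign or phase. This fixes $\iota$ and the previous columns, and preserves the law of the entries that have not yet been treated. The entry $(j+W,j)$ of the resulting band matrix has the modulus of a Gaussian vector of $\F^{N-W-j+1}$. The law of this matrix is therefore that of $H$ biased by
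\begin{equation}\label{Eq:BiasG}
\prod_{j=1}^{N-W}|H_{j+W,j}|^{\beta(N-W-j)}\;.
\end{equation}
For the pair $(H,\iota)$, the vector $k_i$ is supported on the first $i$ coordinates, and its $i$-th coordinate is the product of the $H_{j+W,j}$ over $j\in\{i-W,i-2W,\dots\}$, $j\ge1$. Hence $|H_{j+W,j}|^2$ appears in $\Gamma_{N-s}$ with exponent $\lfloor(N-s-j)/W\rfloor$. By \eqref{Eq:Hermite}, the weight \eqref{Eq:BiasG} equals $\tilde\Gamma(H,\iota)^{\beta/2}$. As in Proposition \ref{Prop:Closed}, the eigenvalue density of $H$ is then proportional to
$$\prod_{k<l}|\lambda_k-\lambda_l|^\beta\,e^{-\frac\beta4\sum_k\lambda_k^2}\ \E\big[\tilde\Gamma(\Lambda,u)^{-\beta/2}\big]\;,$$
where $\Lambda=\mathrm{diag}(\lambda_1,\dots,\lambda_N)$ and $u$ is a uniform $N\times W$ isometry.

\emph{Step 2: Integration of the eigenvectors.} Let $G$ be an $N\times W$ matrix with independent entries of density proportional to $e^{-\beta|x|^2/2}$ on $\F$. By the Gram--Schmidt procedure, $G=uT$ in law, where $T$ is upper triangular and independent of $u$. Its diagonal entries $T_{bb}>0$ are independent, with densities proportional to $x^{\beta(N-b+1)-1}e^{-\beta x^2/2}$. Replacing $u$ by $uT$ transforms the sequence $(k_i)$ in a triangular way, and multiplies $\Gamma_{N-s}$ by $\prod_bT_{bb}^{2\lfloor(N+W-b-s)/W\rfloor}$. By \eqref{Eq:Hermite},
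$$\tilde\Gamma(\Lambda,G)^{-\beta/2}=\tilde\Gamma(\Lambda,u)^{-\beta/2}\prod_{b=1}^WT_{bb}^{-\beta(N-b)}\;.$$
The last product has a finite expectation, so we may replace $u$ by $G$.

A linear combination of $k_1,\dots,k_{N-s}$ is a vector $(G_kp(\lambda_k))_{1\le k\le N}$, where $G_k$ is the $k$-th row of $G$ and $p$ is a column of polynomials whose $b$-th entry has degree at most $(N-b-s)/W$. Such a $p$ is exactly the $s$-th column of an element of $\cP$. Writing each $\Gamma_{N-s}^{-\beta/2}$ as a Gaussian integral, we obtain
$$\tilde\Gamma(\Lambda,G)^{-\beta/2}\propto\int_\cP\ \prod_{k=1}^Ne^{-\frac\beta2|G_kP(\lambda_k)|^2}\,dP\;.$$
The rows $G_k$ are independent, and the expectation of the $k$-th factor is $\det(I+P(\lambda_k)P(\lambda_k)^*)^{-\beta/2}$. Theorem \ref{Th:Gauss} follows from Tonelli's theorem.\qed

\end{document}
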